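# Density greater than six suffices for Gabor frames with Hermite functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every Hermite function generates a Gabor frame over every lattice of density greater than 6, and the constant 6 is sharp. The sufficient densities known before grew with the order $n$: they were $n+1$ for general lattices and $n^{2/3+o(1)}$ for rectangular ones. The proof counts zeros of elliptic functions 2-adically.

## 1. Introduction

Let $h_n$ be the $n$-th Hermite function. For a lattice $\Lambda\subset\mathbb R^2$ put
$$\mathcal G(h_n,\Lambda)=\{e^{2\pi i\xi t}h_n(t-x):(x,\xi)\in\Lambda\}.$$
The *area* of $\Lambda$ is that of a fundamental cell, and the *density* $D$ is its reciprocal.

### Previous results

Gröchenig and Lyubarskii [GL] proved that $\mathcal G(h_n,\Lambda)$ is a frame for $L^2(\mathbb R)$ if $D>n+1$. The main theorem of Abreu and Gröchenig [AG, Theorem 4] is a sampling theorem for the true polyanalytic Fock spaces $\mathcal F_p^{n+1}$ under the same hypothesis. The best later results are these.

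* Faulhuber, Shafkulovska and Zlotnikov [FSZ] showed that $D\ge n^{2/3+\varepsilon}$ suffices for rectangular lattices and large $n$. They also showed that $D\geq 2+\varepsilon$ suffices for large $n$ if one side of the rectangle is at most $n^{-1/2-\varepsilon}$.
* The case $n=1$ was settled by Faulhuber and Petersen [FP] for rectangular lattices, and by Liehr, Shafkulovska and Taylor [LST] for all lattices of rational density.
* Lemvig [L2] proved the frame property for rectangular lattices when $D>1$ is irrational, or when $D=q/p$ in lowest terms with $q-p>n$. For integer $D$ this is again the condition $D>n+1$.

The obstructions found in [LN, L1, HLV] have density at most 4. For general windows of the form (polynomial of degree at most $n$) × (Gaussian), the threshold $n+1$ is optimal, by a result of Ulanovskii and Zlotnikov (see [L2, §1.1]).

### New results

**Theorem 1.** *Let $n\ge0$, and let $\Lambda$ be any lattice of density $D>6$. Then $\mathcal G(h_n,\Lambda)$ is a frame for $L^2(\mathbb R)$. If the $j$-invariant of $\Lambda$ is transcendental, then $D>4$ suffices.*

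The second statement covers all but countably many lattice shapes.

**Theorem 2.** *Let $1\le d\le6$ and $n\equiv d-1\pmod 6$. If $\Lambda$ is a hexagonal lattice of density $d$, then $\mathcal G(h_n,\Lambda)$ is not a frame.*

Thus the optimal density threshold for $h_n$ equals $n+1$ exactly when $n\le5$. It never exceeds 6, and it equals 6 whenever $n\equiv5\pmod6$. The mechanism behind Theorem 2 is the familiar symmetry obstruction of [BZZ, LN, L1], here of order six.

Recall from [AG] that $\mathcal F^{n+1}_p$ is the image of the modulation space $M^p$ under the true polyanalytic Bargmann transform $\mathcal B^{n+1}$, with norm $\|Fe^{-\pi|z|^2/2}\|_{L^p}$.

**Corollary 3.** *Let $\Lambda\subset\mathbb C$ be a lattice of area less than $1/6$, and let $n\ge0$. There is $K\in\mathcal F_1^{n+1}$ such that, for $1\le p\le\infty$ and $F\in\mathcal F_p^{n+1}$,*
$$\|F\|_{\mathcal F_p^{n+1}}\asymp\big\|\big(F(\lambda)e^{-\pi|\lambda|^2/2}\big)_{\lambda\in\Lambda}\big\|_{\ell^p},\qquad F(z)=\sum_{\lambda\in\Lambda}F(\lambda)e^{\pi\bar\lambda z-\pi|\lambda|^2}K(z-\lambda).$$
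*The series converges in norm for $p<\infty$ and pointwise for $p=\infty$.*

*Proof.* By [AG, Theorem 3], a lattice Gabor frame with window in $M^1$ has a dual window $g\in M^1$, and its norm equivalence and expansion extend to every $M^p$. Apply this to the frame given by Theorem 1 for the conjugate lattice $\bar\Lambda$. Then apply $\mathcal B^{n+1}$ as in the proof of [AG, Theorem 4], with $K=\mathcal B^{n+1}g$. ∎

We do not obtain explicit frame bounds or a closed formula for $K$.

### Method

At rational density, failure of the frame property produces a quasi-periodic meromorphic function with poles of a special form. It has $D$ more poles than zeros per cell of the adjoint lattice. We equip $\mathbb C$ with a 2-adic absolute value, a device familiar from Monsky's theorem [M]. We then show that, in a suitable 2-adic disc around each pole, poles outnumber zeros by at most six, whatever $n$ is. The key fact is that the square of a connection is linear in characteristic two. This square is the $p$-curvature of [K].

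## 2. From frames to meromorphic functions

For $w\in\mathbb C$ put
$$\beta_wf(z)=e^{-\pi\bar wz-\pi|w|^2/2}f(z+w),\qquad \tau_wf(z)=e^{\pi\bar wz+\pi|w|^2/2}f(z+w).$$
Then $\tau_w\tau_{w'}=e^{\pi i\operatorname{Im}(w\bar w')}\tau_{w+w'}$, and the same holds for $\beta$ with the conjugate factor. Write $[z^n]f$ for the $n$-th Taylor coefficient of $f$ at $0$.

Identify $(x,\xi)$ with $w=-x+i\xi$. The Bargmann transform sends $h_n$ to a multiple of $z^n$, and time-frequency shifts to unimodular multiples of the unitary operators $\beta_w$ on Fock space. The inner product $\langle f,\beta_{-w}z^n\rangle$ is a constant multiple of $[z^n]\beta_wf$. The adjoint lattice $\Lambda^\circ=D\Lambda$ has area $D$.

In this language, [G, Theorem 3.1] says that the following are equivalent.

1. $\mathcal G(h_n,\Lambda)$ is a frame.
2. No nonzero entire $f=O(e^{\pi|z|^2/2})$ satisfies $[z^n]\beta_wf=0$ for all $w\in\Lambda$.
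3. $(\beta_wz^n)_{w\in\Lambda^\circ}$ is a Riesz sequence.
4. No nonzero bounded $(c_w)_{w\in\Lambda^\circ}$ satisfies $\sum c_w[z^n]\beta_wf=0$ for all polynomials $f$.

The next lemma is the Wronskian argument of [FP, L2], written for arbitrary lattices.

**Lemma 4.** *If $D>1$ is irrational, then $\mathcal G(h_n,\Lambda)$ is a frame.*

*Proof.* Otherwise the functions described in condition 2 form a nonzero space, invariant under $\beta_w$ for $w\in\Lambda$. The operators belonging to a basis of $\Lambda$ commute up to $e^{\pm2\pi i/D}$, which is not a root of unity. Taking determinants shows that the space is infinite-dimensional.

Let $\mathcal W\ne0$ be the Wronskian of $N>n$ independent elements $f_i$. The Wronskian of the $\beta_wf_i$ is $e^{-N\pi\bar wz-N\pi|w|^2/2}\mathcal W(z+w)$. Cauchy's estimates therefore give $\mathcal W(w)=O(e^{N\pi|w|^2/2})$.

For $w\in\Lambda$, the span of the $\beta_wf_i$ has $N$ distinct vanishing orders at $0$, none equal to $n$. So $\mathcal W$ vanishes to order at least $N-n$ at $w$. Jensen's formula gives $(N-n)D\le N$, which is false for large $N$. ∎

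Call a meromorphic function $F$ *pure* if for every $w$ there is a number $a_w(F)$ such that
$$\tau_wF-a_w(F)z^{-n-1}\quad\text{is holomorphic at }0.$$
Pure functions form a vector space that is invariant under all $\tau_w$.

Let $\Gamma$ be a lattice of integer area $q$. A *$\Gamma$-form* is a nonzero pure joint eigenfunction of the $\tau_\gamma$, $\gamma\in\Gamma$. Its system of eigenvalues is its *multiplier*. If $F$ is a $\Gamma$-form, so is every $\tau_wF$.

For $U\subset\mathbb C/\Gamma$, let the *excess* $\operatorname{ex}(F,U)$ be the number of poles minus the number of zeros of $F$ in $U$, counted with multiplicity. The argument principle gives
$$\operatorname{ex}(F,\mathbb C/\Gamma)=q.\tag{1}$$

**Lemma 5.** *Suppose that $\mathcal G(h_n,\Lambda)$ is not a frame and that $\Gamma\subset\Lambda^\circ$ is a lattice of integer area. Then there is a $\Gamma$-form whose poles lie in $\Lambda^\circ$.*

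*Proof.* The $\beta_\gamma$ commute, so suitable signs make $U_\gamma=\pm\beta_\gamma$ a unitary representation of $\Gamma$. For a character $\chi$ of $\Gamma$, the series
$$[f,g]_\chi=\sum_\gamma\overline{\chi(\gamma)}\langle U_\gamma f,g\rangle$$
converges absolutely on entire functions of exponential type. It defines a positive semidefinite form, because $\gamma\mapsto\langle U_\gamma f,f\rangle$ is a positive definite function.

Put $g_i=\beta_{-w_i}z^n$, where the $w_i$ represent $\Lambda^\circ/\Gamma$. The Gram matrix of $(U_\gamma g_i)$ is block Toeplitz, with continuous symbol $([g_i,g_j]_\chi)$. Since condition 3 fails, the symbol is singular for some $\chi$. So $[g,g]_\chi=0$ for a nontrivial combination $g$ of the $g_i$. By Cauchy–Schwarz,
$$\Phi(f):=[f,g]_\chi=\sum_{w\in\Lambda^\circ}c_w[z^n]\beta_wf$$
vanishes on entire functions of exponential type. Here $(c_w)$ is bounded and nonzero.

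The last series also converges when such a function is divided by $\zeta-z$, with $\zeta\notin\Lambda^\circ$. This extension still satisfies $\Phi\circ U_\gamma=\chi(\gamma)\Phi$. Put $F(\zeta)=\Phi\big(1/(\zeta-z)\big)$. The term of index $w$ is the principal part at $w$ of
$$c_we^{-\pi\bar w(\zeta-w)-\pi|w|^2/2}(\zeta-w)^{-n-1}.$$
Hence $F$ is pure and nonzero, with poles in $\Lambda^\circ$.

Finally, put $f=\beta_\gamma1$. Then $\beta_\gamma\big(1/(\zeta+\gamma-z)\big)=f(z)/(\zeta-z)$. This differs from $f(\zeta)/(\zeta-z)$ by an entire function of exponential type. Therefore $\pm\chi(\gamma)F(\zeta+\gamma)=f(\zeta)F(\zeta)$, so $F$ is an eigenfunction of $\tau_\gamma$. ∎

**Proof of Theorem 2.** Let $\sigma$ and $\wp$ be the Weierstrass functions of the hexagonal lattice $\Lambda^\circ$, which has area $d$. Rotational symmetry and Legendre's relation give
$$\sigma(z+w)=\pm e^{\pi\bar w(z+w/2)/d}\sigma(z)\qquad(w\in\Lambda^\circ).$$
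Also, $z^{d+6j}\sigma^{-d}\wp^{3j}$ is a power series in $z^6$ with constant term 1. So some linear combination $F$ of the functions $\sigma^{-d}\wp^{3j}$ has principal part exactly $z^{-n-1}$ at $0$.

This $F$ satisfies $\tau_wF=\pm F$ for $w\in\Lambda^\circ$, and so it has Gaussian decay away from $\Lambda^\circ$. For a polynomial $f$, the residue theorem applied to $fF$ gives $\sum_w\pm[z^n]\beta_wf=0$. Thus condition 4 fails. ∎

## 3. A 2-adic model of the torus

Fix a field isomorphism between $\mathbb C$ and the 2-adic complex field $\mathbb C_2$ [R, Chapter 3]. **From now on, $|\cdot|$ denotes the resulting 2-adic absolute value on $\mathbb C$.** Let $\mathcal O$ be its valuation ring and $\Bbbk$ its residue field, of characteristic two. A bar now denotes reduction to $\Bbbk$.

Divisors, residues and Taylor coefficients of elliptic functions are algebraic notions, so they may be studied with this absolute value.

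### 3.1. Points of order two

Let $\nu$ be a point of order two of $E=\mathbb C/\Gamma$. Let $x_1=\wp(\nu),x_2,x_3$ be the half-period values of $\wp$, and put
$$I(\Gamma,\nu)=\frac{(x_2-x_3)^2}{(x_1-x_2)(x_1-x_3)}.$$
Call $\nu$ *admissible* if $|I|\le1$. An admissible point exists: make $|x_2-x_3|$ minimal.

For the point $(0,0)$ on $Y^2=x(x^2+ax+b)$ we have $I=a^2/b-4$. So $I$ determines $(E,\nu)$ up to isomorphism. The 2-isogeny with kernel $\{0,\nu\}$ replaces $(a,b)$ by $(-2a,a^2-4b)$ [S, III.4.5]. Hence
$$I(\Gamma,\nu)\,I(\Gamma',\nu')=16,\tag{2}$$
where $\Gamma'=\Gamma+\mathbb Z\nu$ and $\nu'$ generates $\frac12\Gamma/\Gamma'$.

### 3.2. Equations

Fix an admissible $\nu$ and a root $k$ of $k^3(k-4)=I\cdot(2k+1)$. Then $0<|k|\le1$. If $|k|>|4|$, then $|I|=|k|^4$; otherwise $|I|\le|256|$.

Consider the curve
$$Y^2+(k+1)xY+\tfrac{k(2k+1)}4Y=x^3+\tfrac k2x^2.\tag{3}$$
The $x$-coordinates of its points of order two are the roots of
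$$(4x+2k+1)\Big(x^2+\tfrac{k(k+2)}4x+\tfrac{k^2(2k+1)}{16}\Big).\tag{4}$$
The point with $x=-(2k+1)/4$ has invariant $k^3(k-4)/(2k+1)=I$. We therefore identify (3) with $E$, and this point with $\nu$.

Put $t=x/Y$. Multiply the variable $z$ by a constant so that $t=z+O(z^2)$. In the new variable $\tau_wF=C_we^{w^*z}F(z+w)$, where $C_w\neq0$ and $w\mapsto w^*$ is additive. Purity is unaffected. Areas always refer to the original variable.

With $p(t)=1+(k+1)t-kt^2/2$, equation (3) becomes $(2t^2x-p)^2=p^2+k(2k+1)t^3$. The differential $dt/(2t^2x-p)$ is holomorphic, and comparison at the origin gives $t'=2t^2x-p$. Put
$$X=1+t,\qquad y=t+t^2/2,\qquad\delta=X'/X.$$
Then
$$X^2=1+2y,\qquad X'^2=(1+ky)^2+2y,\qquad y'^2=(1+(k+2)y)^2+2k^2y^3.\tag{5}$$

The involution $(X,X')\mapsto(-X,-X')$ preserves $dz$, so it is a translation. It sends $0$ to $\nu$. Thus $X(z+\nu)=-X(z)$ and $t(\nu)=-2$, while $y$ and $\delta$ have period $\nu$.

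The function $t$ has two simple poles, $P$ and $P+\nu$, with residues $2/k$ and $-2/k$. Up to an additive constant, $y$ equals $2k^{-2}\wp(z-P)$, where $\wp$ now belongs to $\Gamma+\mathbb Z\nu$.

Define three radii:
$$\rho=\min(1,|2/k|),\qquad r_0=\min(1,|4/k|^{1/2}),\qquad r_1=\min(1,|4/k|^{1/3}).$$
We have $|2|\le r_0\le r_1$, $|2|<r_1$ and $|2|\rho\le r_0^2=r_1^3$. Moreover, $r_0=|2|$ only when $|k|=1$. Let $J=2\int_0^zy\,dz$, as a formal power series.

**Lemma 6.** *Let $0<|\lambda|\le\rho$, $Z=z/\lambda$ and $W=y/\lambda$. Then*
$$W\in Z+Z^2\mathcal O[[Z]],\qquad J/\lambda^2\in Z^2+Z^3\mathcal O[[Z]],\qquad \delta\in1+ky\,\mathcal O[[Z]]\subset1+2\mathcal O[[Z]].$$
*If $|\lambda|<\rho$, the first two series reduce to $Z$ and $Z^2$.*

*Proof.* Put $a=k+2$. By (5),
$$\frac{dZ}{dW}=\sum_{j\ge0}\binom{2j}j\Big(-\frac{k^2\lambda^3}2\Big)^jW^{3j}(1+a\lambda W)^{-2j-1}.$$
Both $a\lambda$ and $k^2\lambda^3/2$ lie in $2\mathcal O$. Expand the last factor. In the $j$-th summand, the coefficient of $W^{3j+i}$ is divisible by $2^e$, where $e=i$ if $j=0$ and $e=i+j+1$ otherwise. In both cases $2^e\ge3j+i+1$.

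Termwise integration therefore shows that $Z$ and $J/\lambda^2=\int2W\,dZ$ are integral power series in $W$. Inverting the first series proves the first two claims. Comparison with the case $|\lambda|=\rho$ gives their reductions.

Finally, $y'=(1+ay)\sqrt{1+4s}$, where $s=k^2y^3/(2(1+ay)^2)$ is integral. Since $\sqrt{1+4s}\in1+2s\mathbb Z[[s]]$, we get $y'\in1+2y+ky\,\mathcal O[[Z]]$. Now use $\delta=y'/(1+2y)$. ∎

### 3.3. Discs

Choose $\theta$ with $|\theta|=r_1$. In the coordinates $\theta^2x,\theta^3Y$, equation (3) has coefficients in $\mathcal O$, and its standard formal parameter is $-t/\theta$. For $r\le r_1$ put
$$\mathcal D(r)=\{0\}\cup\{w\in E:|x(w)|>r^{-2}\}.$$
We use the following standard facts about formal groups [S, Chapter IV and VII.2.2]. They require neither a discrete valuation nor a minimal equation.

* $\mathcal D(r)$ is a subgroup with no nonzero point of odd order. In particular, it has infinite index in $E$.
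* The function $t$ maps $\mathcal D(r)$ bijectively onto the disc $|t|<r$. On this disc, $t^2x$, $t^3Y$ and $t'$ are given by units of $\mathcal O[[t/\theta]]$ with constant term 1.
* The formal logarithm $z(t)$ converges on this disc and vanishes at torsion points.

**Lemma 7.** *The group $\mathcal D(r_0)$ contains no point of order two other than $\nu$, and it contains $\nu$ exactly when $|k|<1$. If $|k|\ge|2|$, all its torsion points lie in $\{0,\nu\}$.*

*Proof.* By (4), $|x(\nu)|=|1/4|$, while the other two points of order two have $|x|=|k/4|$. This proves the first assertion.

If $|k|\ge|2|$ and $|t|<r_0$, then $|y|<r_0^2/|2|=\rho$. Lemma 6 gives $|z(t)|=|y|$. So the logarithm can vanish only at $t=0$ and $t=-2$. ∎

## 4. The local estimate

Keep the notation of §3, and assume that $\Gamma$ has integer area $q$. Write $q=q_1+q_2$ with $q_1-q_2\in\{0,1\}$, and put
$$Q=(q_1-q_2)k/4,\qquad\alpha=qk^2/8.$$

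### 4.1. Residue functionals

Let $F$ be a $\Gamma$-form. Let $N$ be a large integer, to be chosen below in terms of $k$ and $q$ only. Since $E$ is divisible and $\mathcal D(r_1)$ has infinite index, there are $A_1,A_2\notin\mathcal D(r_1)$ such that
$$\operatorname{div}F+q_1(P)+q_2(P+\nu)+2^N(A_1)-2^N(A_2)$$
is the divisor of an elliptic function. Write that function as $\Theta F$. Then $\Theta$ has no zero or pole in $\mathcal D(r_1)$. We use the same $\Theta$ for all forms with the multiplier of $F$; its product with each of them is elliptic.

Put $f_A=(Y-Y(-A))/(x-x(A))$ and $\varphi=f_{A_2}-f_{A_1}$. Then $\varphi$ has simple poles at $A_1,A_2$ with residues $1,-1$, and no other poles. (It is zero if $A_1=A_2$.) The points $\pm A_i$ are integral in the scaled model, so
$$\varphi\in\theta^{-1}\mathcal O[[t/\theta]].\tag{6}$$

The function $\eta=\Theta'/\Theta-Qt-2^N\varphi$ satisfies $\eta(z+\gamma)=\eta(z)+\gamma^*$ for $\gamma\in\Gamma$. Its only poles are simple ones at $P$ and $P+\nu$, both with residue $q/2$. Comparing principal parts gives $\eta'=c-2\alpha y$ for a constant $c$. In particular $\eta'$ has period $\nu$. Since $2\nu\in\Gamma$, it follows that
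$$\eta(z+\nu)=\eta(z)+\nu^*,\qquad\eta=b+cz-\alpha J\quad\text{at }z=0.\tag{7}$$
We will need no information about $b$ and $c$.

Let $\mathcal M=\mathbb C[[z]]\oplus\mathbb C[[z]]\,t$. We identify $g=f_1+f_2t$ with the pair of formal series
$$g_w(z)=f_1(z)+f_2(z)t(z+w),\qquad w\in\{0,\nu\}.$$
Since $t(0)\ne t(\nu)$, every pair of series occurs exactly once. Thus $\mathcal M$ is a ring with a derivation $\partial_z$, and it contains the elliptic functions that are regular at $0$ and $\nu$. The functions $y$ and $\delta$ lie in the subring $\mathbb C[[z]]$. Regard the Taylor series of $\eta$ at $0$ as an element of this subring, and put
$$\nabla=\partial_z+\eta+Qt+2^N\varphi.$$

For $w\in\{0,\nu\}$ define
$$u_w(z)=C_w^{-1}e^{-w^*z}\Theta(z+w),\qquad\ell_w(g)=[z^n](u_wg_w).$$
Since $(\Theta F)(z+w)=u_w\cdot\tau_wF$, purity gives
$$\operatorname{Res}_w(g\,\Theta F\,dz)=a_w(F)\,\ell_w(g).\tag{8}$$

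By (7), $(u_wg_w)'=u_w(\nabla g)_w$. So every $\ell$ in the two-dimensional space $L=\operatorname{span}(\ell_0,\ell_\nu)$ satisfies
$$\ell(z\nabla g)=n\,\ell(g),\qquad\ell(z^{n+1}\mathcal M)=0.\tag{9}$$
Also, $\ell_0(g)$ is a nonzero constant times the value of $\nabla^ng$ at $z=t=0$.

For $\ell\in L$ we have $|\ell(t^j)|=O(|2|^j)$, and $\ell_0(t^j)=0$ for $j>n$. Suppose that $\ell\ne0$, and that either $r>|2|$ or $\ell\in\mathbb C\ell_0$. Define
$$m_r(\ell)=1+\big(\text{the largest }j\text{ that maximizes }|\ell(t^j)|\,r^{-j}\big).$$
Put $m_r(0)=0$.

**Lemma 8.** *Let $r\in\{r_0,r_1\}$, and suppose that the poles of $F$ in $\mathcal D(r)$ lie in $\{0,\nu\}$. Put $\ell=\sum_{w\in\{0,\nu\}\cap\mathcal D(r)}a_w(F)\ell_w$. Then $\operatorname{ex}(F,\mathcal D(r))\le m_r(\ell)$.*

*Proof.* The elliptic function $\Theta F/t'$ is a 2-adic meromorphic function of $t$ on $|t|<r$. There it has the same zeros and poles as $F$. Take $r'<r$ so close to $r$ that all of these lie in $|t|<r'$. By (8), its Laurent expansion on $|t|=r'$ is
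$$\sum_{j\ge0}\ell(t^j)t^{-j-1}+(\text{a power series}).$$
By the theory of Newton polygons [R, Chapter 6], this expansion has a unique dominant term, whose exponent is the number of zeros minus the number of poles. If that exponent is negative and $r'$ is close enough to $r$, it equals $-m_r(\ell)$. ∎

We also need a quadratic twist. Let $y_1$ be a root of $(1+ky)^2+2y$. Then $y_1$ and $-1/2$ are distinct critical values of $y$. Hence $\sqrt{y-y_1}$ and $X=\sqrt{1+2y}$ are meromorphic on $\mathbb C$, and they transform under $\Gamma+\mathbb Z\nu$ by distinct nontrivial quadratic characters. The character of $X$ has kernel $\Gamma$. So $\sqrt{y-y_1}$ transforms under $\Gamma$ by the character $\chi_\nu$ with kernel $2(\Gamma+\mathbb Z\nu)$.

By (5), the zeros of $\sqrt{y-y_1}$ are zeros of $t'$. Its poles are poles of $t$. So neither lie in $\mathcal D(r_1)$. For forms whose multiplier is $\chi_\nu$ times that of $F$, we may therefore use $\Theta\sqrt{y-y_1}$ in place of $\Theta$. This adds
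$$\Delta=\frac{y'}{2(y-y_1)}\in\mathbb C[[z]]$$
to $\nabla$. It gives a space $\widetilde L$ for which (8), (9) and Lemma 8 hold.

### 4.2. Bounds independent of $n$

**Proposition 9.**

* **(a)** *If $q$ is odd, then $m_{r_0}(\ell_0)\le6$. If moreover $|2|\le|k|<1$, then $m_{r_0}(\ell)\le6$ for all $\ell\in L$.*
* **(b)** *If $|k|\le|4|$, or if $q$ is even and $|k|\le|2|$, then $m_{r_1}(\ell_0)\le4$.*
* **(c)** *If $q$ is odd and $|2|\le|k|<1$, then some nonzero $\ell\in L$ has $m_{r_1}(\ell)\le3$.*
* **(d)** *If $q$ is even and $|2|\le|k|<1$, then some nonzero $\ell$ in $L$ or in $\widetilde L$ has $m_{r_1}(\ell)\le3$.*

*Proof.* Assume $|k|<1$ until Step 4. Put $R=\min(\rho,|\alpha|^{-1/3})$. From the definitions:

* If $q$ is even, then $R=\rho$.
* If $q$ is odd, then $R=\min(1,|2Q^2|^{-1/3})$. In this case $R<\rho$ whenever $|k|\ge|2|$, because then $|\alpha|\rho^3=|k|^{-1}>1$.

In particular, $|2Q|R<1$ always, and $R<\rho$ implies $|Q|>1$. Choose $\lambda$ with $|\lambda|=R$, and let $Z,W$ be as in Lemma 6.

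**Step 1: an integral basis.** We use the identities $t'=\delta(1+t)$ and $t^2=2y-2t$.

*Case I: $|Q|>1$.* Let $t_0$ solve $Qt_0(2+t_0)=1+t_0$. Since $|2Q-1|\le|Q|^{1/2}$, we have $|t_0|=|Q|^{-1/2}=r_0$. With $f=t-t_0$,
$$\begin{aligned}(\partial_z+Qt-Qt_0)1&=Qf,\\(\partial_z+Qt-Qt_0)f&=\big(\delta-2Q(1+t_0)\big)f+2Qy+(\delta-1)(1+t_0).\end{aligned}$$
Here $k=4Q$. By Lemma 6, the last two terms add up to an element of $2Qy(1+2\mathcal O[[Z]])$. Put
$$e_0=1,\qquad e_1=\lambda Qf,\qquad H=\lambda(\eta+Qt_0).$$

*Case II: $|Q|\le1$.* Here $(\partial_z+Qt)t=(\delta-2Q)t+\delta+2Qy$. Put
$$e_0=t/\lambda,\qquad e_1=1,\qquad H=\lambda(\eta+1).$$

In both cases let $\mathcal M^\circ=\mathcal O[[Z]]e_0\oplus\mathcal O[[Z]]e_1$.

By Weierstrass division, $1$ and $t/\theta$ form a basis of $\mathcal O[[t/\theta]]$ over $\mathcal O[[2y/\theta^2]]$. The latter ring lies in $\mathcal O[[Z]]$, since $|2|R\le r_1^2$. By (6), the matrix of multiplication by $\varphi$ in the basis $e_0,e_1$ therefore has coefficients bounded in terms of $k$ and $q$. Fix $N$ so that $2^N\varphi\,\mathcal M^\circ\subset2\mathcal M^\circ$.

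In the basis $e_0,e_1$ we now have
$$\lambda\nabla=\partial_Z+H+\Xi,\qquad H=B+CZ-\alpha_1J/\lambda^2,\qquad\alpha_1=\alpha\lambda^3\in\mathcal O.$$
Here $B,C$ are constants, and $\Xi$ is a matrix over $\mathcal O[[Z]]$ whose reduction satisfies
$$\bar\Xi e_0=e_1,\qquad\bar\Xi e_1=Se_0+\bar\lambda e_1.\tag{10}$$
In Case I, $S=\bar\alpha_1\bar W$. In Case II, $S=\bar\lambda^2\bar Q$.

**Step 2: comparison of norms.** Let $r\in\{r_0,r_1\}$ in Case I, and $r=r_1$ in Case II. (If $q$ is odd in Case II, then $r_0=r_1=1$.) Give $\mathbb C[t]$ the norm $\|\sum c_jt^j\|=\max|c_j|r^j$.

The *basis polynomials* $W^ie_0,W^ie_1$ $(i\ge0)$ comprise one polynomial of each degree. Their roots lie in $|t|\le r$, so they form an orthogonal basis. Also $\|W\|=r^2/(|2|R)$.

In Case I,
$$\frac{\|e_1\|}{\|e_0\|}=R|Q|r\ge\min\big(|Q|^{1/2},|k|^{-1/6}\big)>1,\qquad\frac{\|We_0\|}{\|e_1\|}=\frac r{|2Q|R^2}\ge|k|^{-1/6}>1.$$
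So in Case I the norms of the basis polynomials increase strictly with the degree.

In Case II, $\|e_0\|/\|e_1\|=r/\rho$ lies between $\|W\|^{-1}$ and $\|W\|$, because $r>|2|$ and $r^3\ge|2|\rho^2$. Hence in both cases
$$\|W^ie\|\le\|W^{i'}e'\|\qquad(i<i',\ \ e,e'\in\{e_0,e_1\}).\tag{11}$$

Let $0\neq\ell\in L$. It vanishes on all but finitely many basis polynomials. Call a basis polynomial $g$ *extremal* if it maximizes $|\ell(g)|/\|g\|$. We have two criteria.

* **(E1)** If no extremal polynomial has degree at least $2i$, then $m_r(\ell)\le2i$. Indeed, $\ell$ then has norm less than $\|\ell\|$ on $y^i\mathbb C[t]$, and $\|t^{2i}-(2y)^i\|<r^{2i}$.
* **(E2)** If $r=r_1$ and no extremal polynomial has degree at least 3, then $m_r(\ell)\le3$. Indeed, all roots now lie in $|t|<r$. So the monic multiple of the basis polynomial of degree $j$ differs from $t^j$ by a polynomial of norm less than $r^j$.

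Scale $\ell$ so that $\ell(\mathcal M^\circ)=\mathcal O$. It induces a nonzero functional $\bar\ell$ on $\bar{\mathcal M}=\Bbbk[[Z]]e_0\oplus\Bbbk[[Z]]e_1$. Call $\ell$ *short* if $\bar\ell(Z^2\bar{\mathcal M})=0$.

By (11), a short $\ell$ has no extremal polynomial of degree at least 4, so $m_r(\ell)\le4$. If every nonzero element of $L$ is short, choose one that kills the basis polynomial of degree 3. By (E2), it has $m_{r_1}(\ell)\le3$. The same remarks apply to $\widetilde L$.

**Step 3: reduction to characteristic two.** Suppose first that $\max(|B|,|C|)>1$. Divide the first relation in (9) by whichever of $B,C$ is larger in absolute value, and reduce. Then $\bar\ell$ kills $(B'Z+C'Z^2)\bar{\mathcal M}$ for some $(B',C')\ne(0,0)$. So every nonzero $\ell\in L$ is short, and (a)–(d) follow.

Now let $B,C\in\mathcal O$, and put $\bar\nabla=\partial_Z+\bar H+\bar\Xi$. By (9),
$$\bar\ell\big((Z\bar\nabla-n)g\big)=0\qquad(g\in\bar{\mathcal M}).\tag{12}$$
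In characteristic two, the operator
$$\Psi=\bar\nabla^2=\bar H^2+\bar H'+\bar\Xi^2+\bar\Xi'$$
is $\Bbbk[[Z]]$-linear; here primes denote $\partial_Z$. Since $Z^2\Psi=(Z\bar\nabla)^2-Z\bar\nabla$ and $n^2-n$ is even,
$$\bar\ell(Z^2\Psi\bar{\mathcal M})=0.\tag{13}$$
We have $\bar H'=\bar C$, because $dJ/dz=2y$. Put $\psi=\bar H^2+\bar C+S$. Then (10) gives
$$\Psi e_0=\psi e_0+\bar\lambda e_1,\qquad\Psi e_1=(\bar\lambda S+S')e_0+(\psi+\bar\lambda^2)e_1.\tag{14}$$

*(i) Suppose $R<\rho$.* We are in Case I, with
$$\bar\lambda=0,\qquad\bar W=Z,\qquad\bar\alpha_1\ne0,\qquad S=\bar\alpha_1Z,\qquad\bar H=\bar B+\bar CZ+\bar\alpha_1Z^2.$$
For $g=Z^ie$ with $e\in\{e_0,e_1\}$, relation (12) expresses $\bar\ell(Z^{i+3}e)$ through the values $\bar\ell(Z^je')$ with $j\le i+2$. So $\bar\ell$ is nonzero on some basis polynomial of degree at most 5. The norms increase strictly, so (E1) gives $m_{r_0}(\ell)\le6$. This proves (a) when $R<\rho$.

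The coefficient of $Z$ in $\psi$ is $\bar\alpha_1\ne0$. By (13) and (14), $\bar\ell(Z^ie_0)=0$ for $i\ge3$. Choose $\ell\ne0$ in $L$ with $\ell(W^2e_0)=0$.

Suppose that $\bar\ell$ killed $e_0$, $e_1$ and $Ze_0$. It would then kill all $Z^ie_0$. By (12) with $g=Z^ie_0$, it would also kill all $Z^{i+1}e_1$, contradicting $\bar\ell\ne0$. So $\bar\ell$ is nonzero on a basis polynomial of degree at most 2, and (E2) proves (c).

*(ii) Suppose $R=\rho=1$.* This covers (b) and the rest of (a) for $|k|<1$. Take $\lambda=1$.

Let $v$ be evaluation at $z=t=0$, scaled so that $v(e_1)=1$. In both cases $|v(e_0)|<1$, so $\bar v$ extracts the constant term of the coefficient of $e_1$.

By (14), the matrix $\Psi(0)$ has trace 1, so it is invertible or idempotent. Also $\bar v\,\Psi(0)e_0=1$. Hence $\bar v\,\Psi(0)^j\ne0$ for every $j\ge0$.

The functional $\ell_0$ is proportional to $v\circ\nabla^n$. Write $n=2j+i$ with $i\in\{0,1\}$. The reduction of $v\circ\nabla^n$ is
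$$g\mapsto\bar v\,\Psi(0)^j\big((\bar\nabla^ig)(0)\big).$$
It is nonzero, as one sees by taking $g=Z^ie_0$ and $g=Z^ie_1$. It kills $Z^2\bar{\mathcal M}$. So $\ell_0$ is short, and $m_r(\ell_0)\le4$.

*(iii) In the situation of (d),* take $\lambda=2/k$. Then $S=0$, and
$$\det\Psi(0)=\psi(0)\big(\psi(0)+\bar\lambda^2\big).$$
Put $\mu=-1/(ky_1)$. The equation for $y_1$ becomes $(\mu-1)^2=\lambda\mu$. Thus $\mu$ is a unit and $\bar\mu(\bar\mu+\bar\lambda)=1$. By Lemma 6,
$$\lambda\Delta=\frac{\mu y'}{1+\mu ky}\in\mu+2\mathcal O[[Z]].$$
So passing from $L$ to $\widetilde L$ adds the constant $\bar\mu$ to $\bar H$. This adds $\bar\mu^2$ to $\psi$, and it adds $\bar\mu^2(\bar\mu^2+\bar\lambda^2)=1$ to $\det\Psi(0)$.

Hence $\Psi$ is invertible for at least one of the two spaces. By (13), every nonzero element of that space is short. This proves (d).

**Step 4: the case $|k|=1$.** Only the first claim of (a) remains. Here $q$ is odd and $r_0=\rho=|2|$. Use only the expansions at $0$, and put $Z=z/2$ and $T=t/2$.

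Since $T+T^2=y/2$, Lemma 6 gives $\mathcal O[[T]]=\mathcal O[[Z]]$. Moreover, $T=Z+(k+1)Z^2+\cdots$, and $dT/dZ=\delta(1+2T)$ reduces to 1. Fix $N\ge2$. By (6) and (7), $2\nabla=\partial_Z+H$, where
$$H\equiv B+CZ-qk^2J/4+kT\pmod{2\mathcal O[[Z]]}.$$

Scale $\ell_0$ so that $\ell_0(\mathcal O[[Z]])=\mathcal O$. If $\max(|B|,|C|)>1$, then $\bar\ell_0$ kills $Z^2\Bbbk[[Z]]$, as in Step 3.

Otherwise, as in (13), it kills $Z^2(\bar H^2+\bar H')\Bbbk[[Z]]$. Here $\bar H'$ is constant, and the coefficient of $Z^2$ in $\bar H$ is $\bar k^2+\bar k(\bar k+1)=\bar k\ne0$. So $\bar H^2+\bar H'$ vanishes to order at most 4.

In either case $\bar\ell_0$ kills $T^6\Bbbk[[T]]$, which means that $m_{r_0}(\ell_0)\le6$. ∎

## 5. Proof of Theorem 1

Suppose that $D>1$ and that $\mathcal G(h_n,\Lambda)$ is not a frame. By Lemma 4, $D$ is rational. Write $D=2^sa/d$ with $s\in\mathbb Z$ and $a,d$ odd positive integers. Put $\Gamma_0=d\Lambda^\circ$, which has area $2^sad$. Choose an admissible point $\nu_0$ for $\Gamma_0$. We show that $D\le6$.

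**Case 1: $s\le0$.** Define lattices $\Gamma_i$ with admissible points $\nu_i$ as follows. Put
$$\Gamma_{i+1}=2(\Gamma_i+\mathbb Z\nu_i),$$
a sublattice of index two in $\Gamma_i$. Let $\nu_{i+1}'$ generate $\Gamma_i/\Gamma_{i+1}$, and write $I_i=I(\Gamma_i,\nu_i)$. By (2) and scale invariance, $I(\Gamma_{i+1},\nu'_{i+1})=16/I_i$.

* If $|I_i|\ge|16|$, take $\nu_{i+1}=\nu'_{i+1}$. Then $|16|\le|I_{i+1}|\le1$.
* Otherwise $\nu'_{i+1}$ is not admissible. Take any admissible $\nu_{i+1}$; it differs from $\nu'_{i+1}$.

We claim that, for each $i$, either $|I_i|\ge|16|$ or $\nu_i\notin\Gamma_0$. This holds for $i=0$, and the first alternative persists once it occurs. If $|I_i|<|16|$ and $\nu_i\notin\Gamma_0$, then $\frac12\Gamma_{i+1}\cap\Gamma_0=\Gamma_i$. So $\nu'_{i+1}$ is the only point of order two in $\Gamma_0/\Gamma_{i+1}$, and $\nu_{i+1}\notin\Gamma_0$. This proves the claim.

Take $(\Gamma,\nu)=(\Gamma_{-s},\nu_{-s})$. Its area $q=ad$ is odd, and the group $G=\Lambda^\circ/\Gamma$ has order $q/D$. By the claim, either $|k|\ge|2|$ or $\nu\notin G$. Lemma 7 now shows that $G\cap\mathcal D(r_0)\subset\{0,\nu\}$, and that this intersection is trivial unless $|2|\le|k|<1$.

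By Lemma 5 there is a $\Gamma$-form $F$ with poles in $G$. For $w\in\Lambda^\circ$, apply Lemma 8 and Proposition 9(a) to $\tau_wF$. This gives
$$\operatorname{ex}\big(F,w+\mathcal D(r_0)\big)\le6.$$
Cosets of $\mathcal D(r_0)$ that miss $G$ contain no poles, so they have excess at most 0. Summing over all cosets and using (1), we get $q\le6\,\#G$. Thus $D\le6$.

**Case 2: $s\ge1$ and $|I(\Gamma_0,\nu_0)|\le|16|$.** Take $(\Gamma,\nu)=(\Gamma_0,\nu_0)$. Then $q=Dd^2$ is even and $|k|\le|2|$. The group $G=\Lambda^\circ/\Gamma$ has odd order $d^2$, so it meets $\mathcal D(r_1)$ trivially. The same summation, with Proposition 9(b), gives $D\le4$.

**Case 3: $s\ge1$ and $|I(\Gamma_0,\nu_0)|>|16|$.** Choose representatives $\nu_0,\nu\in\mathbb C$ such that $2\nu_0,2\nu$ is a basis of $\Gamma_0$. Put $\Gamma=\mathbb Z\nu_0+2\mathbb Z\nu$, which has integer area $q=Dd^2/2$. By (2), $\nu$ is admissible for $\Gamma$, and $|2|\le|k|<1$. Let $G$ be the image of $\Lambda^\circ$ in $\mathbb C/\Gamma$. It has odd order $d^2$.

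Let $F$ be a $\Gamma_0$-form with poles in $\Lambda^\circ$. Write $\tau_{2\nu_0}F=\epsilon_0^2F$ and $\tau_{2\nu}F=\epsilon_1F$, and put
$$F^\pm=F\pm\epsilon_0^{-1}\tau_{\nu_0}F.$$
Since $\nu_0\notin\Lambda^\circ$, the two summands have disjoint sets of poles. So the $F^\pm$ are $\Gamma$-forms with poles in $G$, and $a_0(F^\pm)=a_0(F)$. Their multipliers differ by $\chi_\nu$, the character with kernel $\Gamma_0$.

The vectors $\nu$ and $\nu_0$ span a cell of area $q/2$. Hence applying $\tau_\nu$ changes a multiplier by $\chi_\nu^q$. Define $F_1,F_2$ as follows.

* If $q$ is odd, put $F_1=F^+$ and $F_2=\tau_\nu F^-$.
* If $q$ is even, put $F_1=F^\pm$ and $F_2=\tau_\nu F_1$, with the sign whose multiplier is supplied by Proposition 9(d).

In both cases $F_1$ and $F_2$ have the same multiplier. For this multiplier, Proposition 9(c) or (d) gives
$$\ell=\kappa_0\ell_0+\kappa_1\ell_\nu\ne0\quad\text{with}\quad m_{r_1}(\ell)\le3.$$
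The poles of $F_1$ lie in $G$ and those of $F_2$ lie in $G+\nu$. Also $a_0(F_1)=a_0(F)$ and $a_\nu(F_2)=\epsilon_1a_0(F)$. Hence
$$F^\#=\kappa_0F_1+\kappa_1\epsilon_1^{-1}F_2$$
is a $\Gamma$-form with poles in $G+\{0,\nu\}$. This set meets $\mathcal D(r_1)$ in $\{0,\nu\}$, and the functional attached to $F^\#$ in Lemma 8 is $a_0(F)\ell$.

Let $w\in2\Lambda^\circ$. Since $dD$ is an integer, $\tau_w$ commutes with $\tau_{w'}$ for every $w'\in\frac12\Gamma_0$. Therefore $\tau_wF^\#=(\tau_wF)^\#$ has the same multiplier as $F^\#$, and its functional is $a_w(F)\ell$. Lemma 8 gives
$$\operatorname{ex}\big(F^\#,w+\mathcal D(r_1)\big)\le3.$$
The lattice $2\Lambda^\circ$ maps onto $G$, so $d^2$ such cosets contain all the poles of $F^\#$. By (1), $Dd^2/2\le3d^2$. Thus $D\le6$, which proves the first assertion of Theorem 1.

**Transcendental $j$.** Choose the isomorphism $\mathbb C\cong\mathbb C_2$ so that $|j(\Lambda^\circ)|>1$. By the modular equation, $j(\Lambda^\circ)$ is integral over $\mathbb Z[j(\Gamma)]$ for every lattice $\Gamma$ commensurable with $\Lambda^\circ$. So all these lattices have $|j(\Gamma)|>1$.

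Since $j=256(1+I)^3/I$, every admissible point has $|I|<|256|$, and hence $|k|\le|4|$. Case 3 therefore does not occur. In Case 1 we have $r_0=r_1$, and Proposition 9(b) replaces 6 by 4. Thus $D\le4$. ∎

## References

[AG] L. D. Abreu, K. Gröchenig, *Banach Gabor frames with Hermite functions: polyanalytic spaces from the Heisenberg group*, Appl. Anal. 91 (2012).

[BZZ] M. Boon, J. Zak, I. J. Zucker, *Rational von Neumann lattices*, J. Math. Phys. 24 (1983).

[FP] M. Faulhuber, P. Petersen, *The frame set of the first Hermite function*, arXiv:2609.02610.

[FSZ] M. Faulhuber, I. Shafkulovska, I. Zlotnikov, *Asymptotic safety regions for Gabor frames generated by Hermite functions*, arXiv:2609.01296.

[G] K. Gröchenig, *Gabor frames without inequalities*, Int. Math. Res. Not. (2007).

[GL] K. Gröchenig, Yu. Lyubarskii, *Gabor frames with Hermite functions*, C. R. Math. Acad. Sci. Paris 344 (2007); *Gabor (super)frames with Hermite functions*, Math. Ann. 345 (2009).

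[HLV] A. Horst, J. Lemvig, A. E. Videbæk, *On the non-frame property of Gabor systems with Hermite generators and the frame set conjecture*, arXiv:2311.01547.

[K] N. M. Katz, *Nilpotent connections and the monodromy theorem*, Publ. Math. IHÉS 39 (1970).

[L1] J. Lemvig, *On some Hermite series identities and their applications to Gabor analysis*, arXiv:1511.09470.

[L2] J. Lemvig, *On the Gabor frame set of polynomial–Gaussian windows*, arXiv:2611.05337.

[LN] Yu. Lyubarskii, P. G. Nes, *Gabor frames with rational density*, arXiv:1108.2684.

[LST] L. Liehr, I. Shafkulovska, M. A. Taylor, *Derivatives of theta functions and a problem of Lyubarskii and Nes*, arXiv:2609.27846.

[M] P. Monsky, *On dividing a square into triangles*, Amer. Math. Monthly 77 (1970).

[R] A. M. Robert, *A Course in p-adic Analysis*, Springer, 2000.

[S] J. H. Silverman, *The Arithmetic of Elliptic Curves*, 2nd ed., Springer, 2009.
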